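# Quantum K-theory and Bethe ansatz beyond quiver varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the genus zero equivariant quantum K-theory, defined by stable maps, of a class of symplectic resolutions. The class contains $T^*(G/P)$ for every simple group $G$ and the minuscule resolutions of affine Grassmannian slices of types A, D, E. We prove that a gauge transformation defined in non-localized K-theory turns the shift operators into explicit products of geometric $R$-matrices and makes the quantum difference equation rational. At a suitable point of big quantum K-theory, the quantum ring is the resulting Bethe algebra. For the slices, the quantum difference equation is the qKZ equation and the ring is that of the XXZ chain of the Langlands dual group.

**Contents.** 1. Introduction. 2. Stable maps and shift operators. 3. Geometric $R$-matrices. 4. The fundamental solution. 5. Quantum difference equation and quantum K-theory ring. 6. Flag varieties, slices and spin chains. Appendix.

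## 1. Introduction

### 1.1. Summary of results

Nekrasov and Shatashvili [NS] predicted that the quantum cohomology and quantum K-theory of many symplectic varieties are algebras of commuting Hamiltonians. In cohomology such descriptions are known for quiver varieties [MO], for $T^*(G/P)$ [BMO, Su, CCCL], and for resolved slices of the affine Grassmannian [D2]. In K-theory, Pushkar, Smirnov and Zeitlin [PSZ] matched $T^*\mathrm{Gr}(k,n)$ with the XXZ chain. The difference equations of all Nakajima varieties were found in [O1, OS].

These K-theoretic results count quasimaps. They require the target to be a symplectic quotient of a vector space, and they rest on rigidity, which comes from a self-dual obstruction theory. Stable maps exist for any target but have no such self-duality. Okounkov [O2, §1.2.8] asked, for Hilbert schemes, whether they can reproduce the quasimap answers. The difficulty of imitating rigidity directly is examined in [Liu].

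Here we obtain the Bethe ansatz description for stable maps, with no quotient presentation of the target. We assume only that the fixed loci of certain subtori of corank one are quiver varieties, in the way that a reductive group is built from copies of $SL_2$. This gives K-theoretic versions of the theorems of Braverman–Maulik–Okounkov and Danilenko. The link between slices and KZ-type equations is also a starting point of Aganagic's work on knot homology [A].

The proof replaces rigidity by three steps.

1. Curve counts prescribe the poles of the fundamental solution.
2. Near infinity along each wall of the torus, a system built from $R$-matrices has a solution with the same poles.
3. These solutions glue, because two non-parallel binomial divisors in a torus always meet.

The use of attracting sets in the first step follows [AO]. The second step rests on Okounkov's theorem for quiver varieties. Affine $R$-matrices go back to Cherednik [Ch], and $R$-matrices of fixed loci of finite subgroups appear in [KS].

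We do not treat all symplectic resolutions. Condition (i) below excludes Hilbert schemes of points, and we do not treat slices of types B and C.

### 1.2. Classical K-theory of $X$

Let $\pi:X\to X_0$ be a conical symplectic resolution with an action of a torus $T=A\times\mathbb C^\times$. The torus $A$ preserves the symplectic form and has finitely many fixed points. The factor $\mathbb C^\times$ contracts $X_0$ to a point $o$. Define the character $\hbar\ne1$ by $TX\cong\hbar\otimes T^*X$.

The $A$-weights of the spaces $T_pX$, $p\in X^A$, are called *roots*. They divide $\mathrm{Lie}_{\mathbb R}A$ into chambers. For a root $\alpha$ put $X^\alpha=X^{\ker\alpha}$.

**Definition.** $X$ is *locally of quiver type* if:

- (i) every root is a primitive character of $A$;
- (ii) some ample line bundle $\theta$ has distinct $A$-weights $\theta_p$ at the fixed points;
- (iii) each component $Y$ of each $X^\alpha$ is, $T$-equivariantly, a Nakajima variety whose stability parameter induces $\theta|_Y$, and $A$ acts on $Y$ by scaling a summand of the framing by $a^\alpha$.

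A *level* is a class $E\in K_T(X)$ for which the quadratic form
$$\sum_{w\in E_p}w^2-\tfrac12\sum_{w\in T_pX}w^2\tag{1}$$
on $\mathrm{Lie}\,A$ does not depend on $p$.

Any polarization is a level. Throughout, $X$ is locally of quiver type and a level $E$ is fixed.

Let $\Bbbk=\mathbb C(\hbar^{1/N},q^{1/N})$ with $N$ sufficiently divisible. Put $\mathcal O=\Bbbk[A]$ and $V=\mathrm{Frac}(\mathcal O)^{X^A}$. Restriction to fixed points gives lattices $K_c\subset K\subset V$. Here $K$ is $K_T(X)$ with scalars extended to $\mathcal O$, and $K_c$ consists of the classes supported on $\pi^{-1}(o)$. An operator is *integral* if it preserves both lattices. Integral operators form an algebra $\mathcal H$. We write $K_0,\mathcal H_0$ for the versions without $q$.

Series $\sum c_dz^d$, $d\in H_2(X,\mathbb Z)$, are completed with respect to the order $\theta\cdot d$. We write $((z))$ for all such series, and $[[z]]$ for those whose nonconstant terms have positive order.

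Fix linearizations of line bundles, compatibly with tensor products. For a cocharacter $\sigma$ of $A$ define $d_\sigma(p)\in H_2(X)$ and operators $\tau_\sigma,t_\sigma$ by
$$L\cdot d_\sigma(p)=\langle L_p,\sigma\rangle,\qquad \tau_\sigma f(a)=f(aq^\sigma),\qquad t_\sigma=z^{d_\sigma}\tau_\sigma .$$
Finally, $q^L$ denotes the shift $z^d\mapsto q^{L\cdot d}z^d$, and $[w]=w^{1/2}-w^{-1/2}$.

### 1.3. Affine $R$-matrices

Let $\mathrm{Stab}_C$ be the matrix of the stable envelope of $X$ for a chamber $C$, and let $\mathrm{Stab}^\alpha_\pm$ be those of $X^\alpha$. They are normalized in Section 3. The matrix
$$R_\alpha=(\mathrm{Stab}^\alpha_-)^{-1}\mathrm{Stab}^\alpha_+$$
depends on $a$ only through $a^\alpha$.

The hyperplanes $\alpha=m$, $m\in\mathbb Z$, divide $\mathrm{Lie}_{\mathbb R}A$ into alcoves. Suppose $\mathfrak a_\pm$ are adjacent along such a hyperplane, with $\alpha>m$ on $\mathfrak a_+$. Put
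$$R(\mathfrak a_-,\mathfrak a_+)=z^{d_y}R_\alpha(q^ma^\alpha)z^{-d_y},$$
where $y$ is a rational point of the hyperplane. The choice of $y$ does not matter, because $d_x$ is constant on the components of $X^\alpha$ when $\langle\alpha,x\rangle=0$. For arbitrary alcoves, multiply these matrices along a gallery. Let $\mathfrak a_C$ be the alcove of $C$ at the origin.

**Theorem 1.** *The matrix $R(\mathfrak a,\mathfrak a')$ does not depend on the gallery. The operators*
$$\mathcal K_\sigma=\mathrm{Stab}_C\;R(\mathfrak a_C,\mathfrak a_C+\sigma)\;t_\sigma\;\mathrm{Stab}_C^{-1}$$
*do not depend on $C$, and $\mathcal K_\sigma\mathcal K_{\sigma'}=\mathcal K_{\sigma+\sigma'}$.*

The *Bethe algebra* of $X$ is the commutant of the operators $\mathcal K_\sigma|_{q=1}$ in $\mathcal H_0[[z]]$.

### 1.4. Quantum K-theory and Bethe ansatz

We use the quantum K-theory of Givental and Lee [G, Lee], twisted by $\det^{-1}H^\bullet(f^*E)$ as in [RZ]. A point $b=O(z)$ of $K_0[[z]]$ determines a quantum product $\star_b$, shift operators $S^b_\sigma$, and operators $M^b_L$ of the quantum difference equation. They are defined in Section 2, where $z$ is also rescaled by powers of $\hbar$. The small theory is $b=0$.

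**Theorem 2.** *For every $b$ there is $P_b=1+O(z)$ in $\mathcal H[[z]]$ such that $P_bS^b_\sigma P_b^{-1}=\mathcal K_\sigma$ for all $\sigma$.*

The integrality of $P_b$ is essential. Over the fraction field, the quantum difference equation is formally equivalent to its classical limit.

**Theorem 3.** *One can normalize $P_b$ so that*
$$M_L(z)=P_b(z)\,M^b_L(z)\,P_b(zq^L)^{-1}$$
*is independent of $b$ and rational in $z$. Up to a scalar, $M_L$ is the only element of $\mathcal H\otimes\Bbbk(z)$ such that $M_Lq^L$ commutes with all $\mathcal K_\sigma$.*

**Theorem 4.** *There is a point $b$ at which a scalar multiple of $P_b$ is regular and invertible at $q=1$. Its value at $q=1$ identifies $(K_0[[z]],\star_b)$ with the Bethe algebra. The rational operators $M_L|_{q=1}$ correspond to classes $L+O(z)$, and they generate the ring after localization.*

The point $b$ is constructed recursively. We do not give a closed formula for it.

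### 1.5. Flag varieties, slices and the XXZ model

**Theorem 5.** *The following varieties are locally of quiver type and have a level.*

1. *$T^*(G/P)$, for any adjoint simple group $G$. For $T^*(G/B)$ one can take $E=0$, so Theorems 2–4 hold for untwisted Givental–Lee theory.*
2. *The resolved slices $\mathrm{Gr}^{\lambda_1,\dots,\lambda_n}_\mu$, for $G$ adjoint of type ADE and $\lambda_i$ minuscule.*
3. *Nakajima varieties of type ADE framed at minuscule vertices.*

For $T^*(G/P)$ the nontrivial blocks of $R_\alpha$ are six-vertex matrices
$$\frac1{[\hbar u]}\begin{pmatrix}-[u]&[\hbar]u^{1/2}\\ [\hbar]u^{-1/2}&-[u]\end{pmatrix},\qquad u=a^\alpha ,\tag{2}$$
and $\mathcal K_\sigma$ is an affine qKZ system of the kind introduced in [Ch]. For $T^*\mathrm{Gr}(k,n)$, stable maps therefore give the localized ring found in [PSZ] with quasimaps.

For a slice, put $v=\hbar^{1/2}$. Let $V_i=V_{\lambda_i}(z_i)$ be the minuscule evaluation modules of $U_v(\widehat{\mathfrak g^\vee})$. The fixed points label the standard basis of $(V_1\otimes\dots\otimes V_n)[\mu]$, which we identify with the stable basis of the dominant chamber. Let $\check R_j$ be the intertwiner exchanging the factors in positions $j$ and $j+1$. Let $\rho$ act on the last factor by the torus element $av^{-\mu}$ and move that factor to the front.

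**Theorem 6.** *For the natural line bundles $L_1,\dots,L_n$ on the slice, $M_{L_i}q^{L_i}$ is a scalar multiple of the qKZ operator of [FR],*
$$\check R_{i-1}^{-1}\cdots\check R_1^{-1}\;\rho\;q^{z_i\partial/\partial z_i}\;\check R_{n-1}\cdots\check R_i .\tag{3}$$
*The localized ring of Theorem 4 is the algebra of transfer matrices of the XXZ chain on this weight space, with twist $av^{-\mu}$.*

### 1.6. Correspondence table

Theorem 6 is the mirror image of the result of [PSZ].

| XXZ chain | $T^*\mathrm{Gr}(k,n)$ | Resolved slice |
|---|---|---|
| inhomogeneities | equivariant parameters | Kähler parameters |
| twist | Kähler parameter | equivariant parameters |
| qKZ operators | shift operators | quantum difference operators |
| difference operators in the twist | quantum difference operator | shift operators |

## 2. Stable maps and shift operators

### 2.1. Lattices in K-theory

A generic cocharacter of $T$ near the conical one paves $X$ by attracting cells and $\pi^{-1}(o)$ by repelling cells. So $K$ and $K_c$ are free and dual under $\chi$. Also, $H_2(X,\mathbb Z)$ is spanned by $T$-invariant curves and is dual to $\mathrm{Pic}\,X$. The same holds for fixed loci of subgroups of $A$.

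For a chamber $C$, let $K_C$ be the lattice of classes supported on the attracting set of $C$. The closures of the attracting cells give a basis of $K_C$. This basis is triangular for the closure order, with diagonal entries $\Lambda_{-1}N_{-,p}^\vee$, where $N_{-,p}\subset T_pX$ is the repelling part. If $p'<p$ and $\xi\in\overline C$, then
$$\langle\theta_p-\theta_{p'},\xi\rangle\ge0,\ \text{ with equality only if $p,p'$ lie in one component of }X^\xi.\tag{4}$$

For a tangent weight $u$ of $T$ and $m\in\mathbb Z$, the divisor $D(u,m)=\{uq^m=1\}$ is prime by (i). We call these divisors *special*, and *parallel to $\alpha$* if $u|_A=\pm\alpha$. Let $\mathcal O^\circ$ be the ring of functions whose poles are special. A subscript $D$ denotes localization, and $V_D=\mathcal O_D^{X^A}$.

By the localization theorem, all our lattices equal $V_D$ unless $D=D(u,0)$. At $D(u,0)$ they agree with the corresponding lattices of $X^\alpha$. The torus $T$ acts on $X_0^{\ker u}$ through $u$, so $C$ attracts either all of this set or only $o$. Hence $K_{C,D}$ depends only on the sign of $\alpha$ on $C$, and the two signs give $K_D$ and $K_{c,D}$.

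It follows that $K_C$ and $K_{-C}$ are dual. An operator is integral exactly when it preserves all $K_{C,D}$. A diagonal integral operator $h$ is multiplication by the class $h(1)\in K$.

Call a vector *constant* if its entries lie in $\Bbbk$.

**Lemma 1.** *(a) A constant vector in $K$ is a scalar.*

*(b) Let $f\in\mathcal O^{X^A}$. Suppose that for each root $\alpha$ there is a constant vector $c_\alpha$ with $f+c_\alpha\in K(X^\alpha)$. Then $f+c\in K$ for some constant vector $c$.*

*Proof.* Order the cells of $X$ so that the union $X_i$ of the first $i$ is open. Let $p_i$ be the fixed point of the $i$-th cell and $e_i$ its normal Euler class. The classes on $X_i$ that vanish at $p_1,\dots,p_{i-1}$ take at $p_i$ exactly the values $e_i\mathcal O$, and they extend to $X$. For $i>1$ the element $e_i$ is not a unit. This proves (a) by induction. It also proves (a) for $Y\cap X_i$, where $Y$ is a component of $X^\alpha$.

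For (b), subtract elements of $K$ and constant vectors, so that by induction $f$ vanishes at $p_1,\dots,p_{i-1}$. Write $e_i=\prod e_i^\alpha$, grouping parallel factors. Let $Y\ni p_i$ be a component of $X^\alpha$. By (a), $c_\alpha$ is a scalar on $Y\cap X_{i-1}$. Hence $f(p_i)$ is congruent to a constant modulo $e_i^\alpha$.

Non-parallel binomial divisors in a torus meet, so these constants agree for all $\alpha$ with $e_i^\alpha\ne1$. Thus $f(p_i)$ is constant modulo $e_i$, and we can make it vanish too. ∎

### 2.2. Twisted invariants

On $\overline M_{0,n+2}(X,d)$ put $\mathcal O_E=\mathcal O^{\rm vir}\otimes\det^{-1}H^\bullet(f^*E)$. Let $\psi$ be the cotangent line at the second marking. Define
$$\Psi_b\,\gamma=\gamma+\det E\otimes\sum_{(d,n)\ne(0,0)}\frac{z^d}{n!}\,\mathrm{ev}_{2*}\!\left(\frac{\mathcal O_E\otimes\mathrm{ev}_1^*\gamma\otimes\prod_{i>2}\mathrm{ev}_i^*b}{1-q^{-1}\psi}\right).$$
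The product $\star_b$ is commutative, associative and independent of $q$, and it equals $\otimes$ at $z=0$. The WDVV and string equations give
$$(1-q^{-1})\,\partial_\gamma\Psi_b=\Psi_b\circ(\gamma\star_b),\tag{5}$$
where $\partial_\gamma$ differentiates in $b$. See [G, RZ] and [H, §4.1].

### 2.3. Shift operators

Let $\eta=(\det E)^{1/2}$, up to a constant monomial fixed in Section 3.2. Define diagonal difference operators
$$s_\sigma=z^{d_\sigma(p)}q^{-\langle\eta_p,\sigma\rangle}\prod_{w\in T_pX}\ \prod_{i=1}^{\langle w,\sigma\rangle}[wq^i]^{-1}\cdot\tau_\sigma ,$$
where $\prod_{i=1}^mx_i$ means $\prod_{i=m+1}^0x_i^{-1}$ for $m<0$. They satisfy $s_\sigma s_{\sigma'}=s_{\sigma+\sigma'}$ and commute with $Lq^L$. Put
$$S^b_\sigma=\Psi_b^{-1}s_\sigma\Psi_b,\qquad M^b_L=\Psi_b(z)^{-1}L\,\Psi_b(zq^L).$$

These operators count sections, by the usual localization argument [MO, Ch. 8], which we recall. Consider the $X$-bundle over $\mathbb P^1$ with clutching function $\sigma$. Let $\mathbb C^\times_q$ rotate the base, with cotangent weight $q$ at $0$, and act trivially on the fibre over $0$.

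Let $\langle\gamma,\gamma'\rangle_\sigma$ be the series of Euler characteristics of $\mathcal O_E$ over stable maps of degree one over $\mathbb P^1$. We insert $\gamma$ over $0$, $\gamma'$ over $\infty$, and $b$ at any number of further points. A fixed map is a constant section $p$ with trees attached over $0$ and $\infty$. So
$$\langle\gamma,\gamma'\rangle_\sigma=\sum_p(\Psi_b|_{q\to q^{-1}}\gamma)_p\;e_\sigma(p)\;\tau_\sigma(\Psi_b\gamma')_p,\qquad e_\sigma(p)=\frac{z^{d_\sigma(p)}\det^{-1}H^\bullet(E_p)}{\Lambda_{-1}H^\bullet(T_pX)^\vee}.$$
A weight $w$ with $\langle w,\sigma\rangle=m$ contributes $w(1-q^{m+1})/(1-q)$ to $H^\bullet$. Hence $e_\sigma/e_0$ is $z^{d_\sigma}\prod\prod[wq^i]^{-1}$ times the monomial
$$\prod_{w\in T_pX}\big(w^mq^{m(m+1)/2}\big)^{1/2}\Big/\prod_{w\in E_p}w^mq^{m(m+1)/2}.$$

By (1), the class $2\,\mathrm{ch}_2E-\mathrm{ch}_2TX\in H^4_T(X,\mathbb Q)$ is a constant plus $c_1(\hbar)$ times a divisor. So this monomial is a scalar times $\hbar^{L_0\cdot d_\sigma(p)}q^{-\langle\eta_p,\sigma\rangle}$, for a fixed $L_0\in\mathrm{Pic}(X)\otimes\mathbb Q$. In all series of stable maps we replace $z^d$ by $z^d\hbar^{-L_0\cdot d}$, once and for all. Then, up to a scalar monomial,
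$$\langle\gamma,\gamma'\rangle_\sigma=\langle\gamma,S^b_\sigma\gamma'\rangle_0 .\tag{6}$$

**Proposition 1.** *Let $D=D(u,0)$.*

*(a) The coefficients of $\Psi_b$ have entries in $\mathcal O^\circ$ and preserve each $K_{C,D}$.*

*(b) $S^b_\sigma$ and $M^b_L$ are regular at $q=1$, and $M_L^b\in\mathcal H[[z]]$.*

*(c) For $\sigma\in C$ and $D'=D(u,-\langle u,\sigma\rangle)$, the operator $S^b_\sigma$ maps $V_{D'}((z))$ onto $K_{C,D}((z))$.*

*Proof.* (a) The map $(\mathrm{ev}_1,\mathrm{ev}_2)$ is proper and lands in $X\times_{X_0}X$. So each power of $\psi$ gives an integral operator. By (i), $T$ acts on any invariant curve through a tangent weight. Localization therefore shows that each coefficient of $\Psi_b$ is rational in $q$, with $q$-denominator a product of factors $1-uq^k$ and $1-q^k$, $k\neq0$. Multiplying by this product gives a Laurent polynomial in $q$ with integral coefficients.

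(b) For $\sigma=0$ the moduli spaces are proper over $X_0$, and $\langle\gamma,\gamma'\rangle_0=\chi(\gamma\gamma'\det^{-1}E)+O(z)$. So this pairing is perfect between $K[[z]]$ and $K_c[[z]]$, in either order. For any $\sigma$ the $T$-fixed loci are proper, so the pairings have no pole at $q=1$. Now (6) gives the claim for $S^b_\sigma$.

For $\sigma=0$, insert the line bundle $\det H^\bullet(f^*L\otimes\mathcal O_\infty)$, with $\mathcal O_\infty$ pulled back from $\mathbb P^1$. On a fixed map of degree $d$ over $\infty$ it equals $L_pq^{L\cdot d}$. The resulting count is $\langle\gamma,M^b_L\gamma'\rangle_0$, which gives both claims for $M_L^b$.

(c) A $\mathbb C^\times_q$-fixed section of the $X_0$-bundle is constant over $\mathbb A^1$. It extends over $\infty$ only if its value is attracted by $\sigma$. If $\gamma\in K_{-C}$, the support of $\gamma$ forces this value to be $o$. The relevant part of the $\mathbb C^\times_q$-fixed locus is then proper.

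Thus each coefficient of $\langle\gamma,\gamma'\rangle_\sigma$, $\gamma'\in K$, expands in $q$ with coefficients regular on $A$. So it has no pole on $D$. By (6) and duality, $S^b_\sigma V_{D'}\subset K_{C,D}((z))$.

The same argument for $-\sigma$, with $0$ and $\infty$ exchanged, shows that $\langle\gamma,\gamma'\rangle_{-\sigma}$ is regular on $D'$ for $\gamma\in K$ and $\gamma'\in K_C$. So $S^b_{-\sigma}=(S_\sigma^b)^{-1}$ maps $K_{C,D}$ into $V_{D'}((z))$. ∎

## 3. Geometric $R$-matrices

### 3.1. Stable envelopes

For rational $y\in\mathrm{Lie}_{\mathbb R}A$, let $X^y$ be the fixed locus of $e^{2\pi iy}$. Its roots are the $\alpha$ with $\langle\alpha,y\rangle\in\mathbb Z$. We use $y=0$ and one point on each codimension two face of the alcoves, which gives finitely many points modulo cocharacters. All exponents of $a$ will have denominator dividing $N$.

Fix a finite set $\Xi$ of cocharacters containing a generic one in each chamber and each facet of each $X^y$. Choose a rational $\varepsilon>0$ with $|\varepsilon\langle\theta_p-\theta_{p'},\xi\rangle|<1/N$ for all $\xi\in\Xi$.

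A cocharacter $\xi$ defines a valuation with $\deg_\xi a^\lambda=\langle\lambda,\xi\rangle$. We give a matrix entry $M_{p'p}$ the degree
$$\deg_\xi M_{p'p}+\varepsilon\langle\theta_p-\theta_{p'},\xi\rangle .$$
A matrix is *bounded* if all its entries have degree $\ge0$ for all $\xi$. For a given $\xi$, let $\overline M$ be its part of degree zero. By the choice of $\varepsilon$,
$$\xi\in\Xi,\quad\langle\theta_p-\theta_{p'},\xi\rangle\ne0\quad\Longrightarrow\quad\overline M_{p'p}=0.\tag{7}$$

Let $Z$ be $X^y$ or $X^\alpha$, and let $\zeta$ be a fractional equivariant line bundle on $Z$. Put
$$\delta_C=\mathrm{diag}\Big(\zeta_p\prod_{w\in N_{-,p}}[w]\Big).$$

**Proposition 2.** *There is a unique bounded unipotent matrix $U_C$, triangular for the closure order, such that the columns of $\mathrm{Stab}_C=\delta_CU_C$ are monomial multiples of elements of $K_C(Z)$.*

*Let $C_\pm$ be adjacent along $\alpha^\perp$, and let $\xi\in\Xi$ lie in their common facet. Let $N_-$ be the $\xi$-negative normal bundle of $Z^\alpha$. Then $\overline U_{C_\pm}$ and $\mathrm{Stab}_{C_-}^{-1}\mathrm{Stab}_{C_+}$ equal the corresponding matrices of $Z^\alpha$ for the bundle $\zeta\otimes(\det N_-)^{1/2}$.*

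This is standard when a polarization exists [O1, O3]. We do not assume one, so a proof is given in the Appendix.

Twisting $\zeta$ by an integral line bundle, or by a locally constant monomial, changes neither $U_C$ nor the $R$-matrices. We take $\zeta=\eta$ on $X$ and $\zeta=1$ on $X^\alpha$.

### 3.2. The Yang–Baxter equation

**Lemma 2.** *There is a fractional line bundle $\eta_y$ on $X^y$, with $\eta_0=\eta$, such that $\eta_y\otimes(\det N_-)^{1/2}$ has integral Chern class on $X^\alpha$ for every root $\alpha$ of $X^y$. Here $N_-$ is taken in $X^y$.*

*Proof.* Let $E_r$ and $T_r$, $0\le r<1$, be the parts of $E$ and $TX$ on which $e^{2\pi iy}$ acts by $e^{2\pi ir}$. Put
$$c_1(\eta_y)=\tfrac12c_1(E)-\sum_r r\,c_1(E_r)+\tfrac12\sum_r r\,c_1(T_r).$$

It suffices to compute degrees on the normalization of a compact invariant curve in $X^\alpha$. There $E$ and $TX$ split into line bundles. A summand of degree $k$ has $A$-weights $w$ and $w-k\alpha$ at the two ends. The summands of $TX$ come in dual pairs. Let $\sum'$ denote the sum over the summands of $E$, minus the sum over one member of each pair.

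Condition (1) at the two ends gives $2\sum'kw=(\sum'k^2)\alpha$. Since $\alpha$ is primitive, $\sum'k^2$ is even. Therefore
$$\deg E\equiv\sum_{\rm pairs}k\pmod 2,\qquad {\sum}'k\langle w,y\rangle\in\mathbb Z .$$

Substitute $r=\langle w,y\rangle-\lfloor\langle w,y\rangle\rfloor$ in $\deg\eta_y$. Modulo $2$, a dual pair contributes $k$ to $\sum k\lfloor\langle w,y\rangle\rfloor$ if $r\neq0$, and $0$ if $r=0$. Hence $\deg\eta_y\equiv\frac12\sum k$ modulo $\mathbb Z$, where the sum runs over the pairs tangent to $X^y$. The pairs tangent to $X^\alpha$ have $k\in\{0,\pm2\}$. The others give $\frac12\deg N_-$. ∎

*Proof of Theorem 1.* By Proposition 2 and Lemma 2, the $R$-matrices of $(X^y,\eta_y)$ between adjacent chambers are the $R_\alpha$. Their product around a codimension two face through $y$ telescopes to $1$. Conjugating by $t_y$ gives the same relation for the matrices $R(\mathfrak a,\mathfrak a')$, so the gallery does not matter.

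The case $y=0$ gives $R(\mathfrak a_{C'},\mathfrak a_C)=\mathrm{Stab}_{C'}^{-1}\mathrm{Stab}_C$, so $\mathcal K_\sigma$ is independent of $C$. The group law follows from $t_\sigma R(\mathfrak a,\mathfrak a')t_\sigma^{-1}=R(\mathfrak a+\sigma,\mathfrak a'+\sigma)$. ∎

The fractional part of the $A$-weight of $\eta_p(\det N_{-,p})^{1/2}$ does not depend on $C$. By Lemma 2 it does not depend on $p$. We remove it by a constant twist of $\eta$. The columns of $\mathrm{Stab}_C$ are then a basis of $K_C$.

For $\sigma\in C$ we have
$$\mathcal K_\sigma=\mathrm{Stab}_C\;R(\mathfrak a_C,\mathfrak a_{-C}+\sigma)\;t_\sigma\;\mathrm{Stab}_{-C}^{-1}.\tag{8}$$
The middle factor involves only the walls $\alpha=m$ with $0<m<\langle\alpha,\sigma\rangle$, so it is regular and invertible at $D(u,0)$. In the notation of Proposition 1(c),
$$\mathcal K_\sigma\,V_{D'}((z))=K_{C,D}((z)).\tag{9}$$

### 3.3. Formal diagonalization

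Call $\sigma$ *generic* if it lies in a chamber and the numbers $\langle\theta_p,\sigma\rangle$ are distinct. The entries of $s_\sigma$ then have distinct orders in $z$. Comparing orders gives two facts about a diagonal difference operator with distinct orders:

- any operator commuting with it is diagonal;
- any matrix $1+O(z)$ conjugating it to a diagonal operator is diagonal.

**Proposition 3.** *There is a unique $W=1+O(z)$ over $\mathcal O^\circ$, with diagonal entries $1$, such that*
$$W\mathcal K_\sigma W^{-1}=\lambda_\sigma s_\sigma$$
*for all $\sigma$, where $\lambda_\sigma=1+O(z)$ is diagonal. The coefficients of $\lambda_\sigma$ and $\delta_C^{-1}W\delta_C$ are bounded and regular at $q=1$.*

*Proof.* Let $\sigma\in C$ be generic, and order the fixed points by $\langle\theta_p,\sigma\rangle$. Compute (8) along a small translate of the segment $[0,\sigma]$. Write each $R_\alpha$ as a ratio of stable envelopes. Then $\delta_C^{-1}\mathcal K_\sigma\delta_C$ is a product of blocks $UxU'$, followed by $\tau_\sigma$.

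Here $U$ and $U'$ are bounded and unipotent, upper and lower respectively. The matrix $x$ is diagonal. Its entries are bounded units times powers of $z$, possibly fractional, of increasing order. The product of the diagonal factors, with $\tau_\sigma$, is $\delta_C^{-1}s_\sigma\delta_C$.

Let $\mathcal G$ be the group of series $1+O(z)$ whose coefficients are bounded and regular at $q=1$. Both $x^{-1}Ux$ and $g=xU'x^{-1}$ lie in $\mathcal G$. So
$$UxU'=(UgU^{-1})\,x\,(x^{-1}Ux)\in\mathcal Gx\mathcal G .$$
Gauss decomposition in $\mathcal G$ gives $x\mathcal Gx'\subset\mathcal Gxx'\mathcal G$. Hence our operator is $\mathcal G$-conjugate to $g\,\delta_C^{-1}s_\sigma\delta_C$ for some $g\in\mathcal G$.

Write $g=g_-g_0g_+$. Move $g_-$ and $g_+$ once around the product, in opposite directions. Passing through the diagonal operator raises the order of their off-diagonal entries. Iteration makes $g$ diagonal.

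The two facts above show that $W$ is unique and diagonalizes every $\mathcal K_{\sigma'}$. Uniqueness also excludes fractional powers of $z$. Generic cocharacters generate the lattice, so the formula holds for all $\sigma$. ∎

## 4. The fundamental solution

### 4.1. Rank one

Condition (iii) is used only in the next statement.

**Proposition 4.** *Let $Y$ be a component of $X^\alpha$ and let $\langle\alpha,\sigma\rangle=1$. There is a matrix $\Phi^Y=1+O(z)$ in the Kähler variables of $Y$ such that:*

- *its entries lie in $\mathcal O^\circ$ and depend on $a$ only through $a^\alpha$;*
- *it preserves $K(Y)_D$ and $K_c(Y)_D$ for each $D=D(u,0)$;*
- *it conjugates $\mathrm{Stab}^\alpha_+\,t_\sigma(\mathrm{Stab}^\alpha_-)^{-1}$ to a diagonal operator whose entries are monomials in $z$.*

*Proof.* We use [O1, Theorems 8.2.20 and 9.3.1]. For a cocharacter scaling a summand of the framing, they say the following. The quasimap capping operator conjugates the classical shift operator, which here is diagonal and monomial in $z$, to $\mathrm{Stab}_+z^{\deg}\tau_\sigma\mathrm{Stab}_-^{-1}$. The slope is small and anti-ample, and $z$ is rescaled by signs and powers of $q,\hbar$.

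The capping operator is a proper pushforward to $Y\times_{Y_0}Y$ of the symmetrized virtual structure sheaf divided by one node-smoothing factor [PSZ, §2.7]. So the proof of Proposition 1(a) applies to it. Take its inverse and keep only the terms whose degree lies in $H_2(Y)$, which embeds in the lattice of quasimap degrees [MN]. These terms solve the same linear equation. By (iii), the nonconstant ones have positive order.

It remains to compare normalizations. The envelopes of [O1] contain a factor $(\det T^{1/2}Y)^{1/2}$. All tangent $A$-weights of $Y$ are $\pm\alpha$, so this is an integral line bundle up to a constant. Twisting by a line bundle conjugates the operator and rescales $z$, which does not affect the statement.

Finally, the envelopes for opposite chambers and opposite slopes are dual [OS, §2]. So the inverse adjoint, with $q$ replaced by $q^{-1}$, converts the solution for a small anti-ample slope into one for a small ample slope. ∎

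### 4.2. The solution near a wall

Fix a root $\alpha$, adjacent chambers $C_\pm$ with $\pm\alpha>0$, and $\xi\in\Xi$ in their common facet. Split the normal bundle of $X^\alpha$ as $N_+\oplus N_-$ by the sign of $\xi$.

Let $\widehat{\mathcal O}_\alpha$ be the ring of series $\sum_{j\ge j_0}\varphi_j$, where $\varphi_j\in\mathcal O^\circ$ is homogeneous of $\xi$-degree $j$ and has only poles parallel to $\alpha$. Expanding the other denominators embeds $\mathcal O^\circ$ in $\widehat{\mathcal O}_\alpha$.

For a special divisor $D$ parallel to $\alpha$, let $\widehat K_{\pm,D}$ be the span of the columns of $\mathrm{Stab}_{C_\pm}$ over the series whose terms are regular at $D$. By Section 2.1, the columns of $\mathrm{Stab}^\alpha_\pm$ have the same span, once their half-integral monomial factors are removed. A vector over $\mathcal O^\circ$ lies in $K_{C_\pm,D}$ exactly when its expansion lies in $\widehat K_{\pm,D}$.

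**Proposition 5.** *There is a diagonal matrix $\Delta_\alpha=1+O(z)$ over $\widehat{\mathcal O}_\alpha$ such that $\Phi_\alpha=\Delta_\alpha W$ satisfies $\Phi_\alpha\mathcal K_\sigma=s_\sigma\Phi_\alpha$ for all $\sigma$, and preserves $\widehat K_{\pm,D}[[z]]$ for all $D=D(u,0)$ parallel to $\alpha$.*

*Proof.* Let $C$ be $C_+$ or $C_-$. Let $\delta^\alpha$ and $\mathrm{Stab}^\alpha$ carry the same sign. Bars denote parts of $\xi$-degree zero.

*Step 1: the leading system.* If $\langle\beta,\xi\rangle>0$, then (7) gives
$$\overline R_\beta=\mathrm{diag}\big((-\hbar^{1/2})^{\dim_pX^\beta/2}\big).$$
Put $\bar t_\sigma=(-\hbar^{1/2})^{\langle\det N_+,\sigma\rangle}t_\sigma$. On each component of $X^\alpha$ this is $t_\sigma$ with rescaled Kähler variables, up to a scalar.

Counting the walls crossed and using Proposition 2, we find that the degree zero part of $\delta_C^{-1}\mathcal K_\sigma\delta_C$ is $(\delta^\alpha)^{-1}\mathcal K^\alpha_\sigma\delta^\alpha$, where
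$$\mathcal K_\sigma^\alpha=\begin{cases}\bar t_\sigma,&\langle\alpha,\sigma\rangle=0,\\ \mathrm{Stab}^\alpha_+\,\bar t_\sigma\,(\mathrm{Stab}^\alpha_-)^{-1},&\langle\alpha,\sigma\rangle=1.\end{cases}$$
These operators are diagonalized by $\Phi^0=\bigoplus_Y\Phi^Y$, taken with the rescaled variables.

Let $\Delta^0$ be the diagonal part of $\Phi^0$. Uniqueness of the diagonalization gives
$$(\delta^\alpha)^{-1}\Phi^0\delta^\alpha=\Delta^0\,\overline{\delta_C^{-1}W\delta_C},\qquad\overline\lambda_\sigma=\tau_\sigma(\Delta^0)/\Delta^0 .\tag{10}$$

*Step 2: the diagonal factor.* By (10), $\overline\lambda_\xi=1$. Put
$$\Delta_\alpha=\Delta^0\exp\sum_{j>0}\frac{(\log\lambda_\xi)_j}{q^j-1}.$$
Then $\tau_\xi\Delta_\alpha=\lambda_\xi\Delta_\alpha$. Since the operators $\lambda_\sigma s_\sigma$ commute, $\lambda_\sigma\Delta_\alpha/\tau_\sigma(\Delta_\alpha)$ is $\tau_\xi$-invariant. It therefore has degree zero, and it equals $1$ by (10). This proves the difference equation.

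*Step 3: the poles.* Consider the $q$-Gamma class
$$\Gamma=\eta\,(\det N_-)^{1/2}\prod_{w\in N_+}\prod_{i\ge0}\frac{1-q^iw/\hbar}{1-q^{i+1}w},$$
expanded in powers of the $w$. By Lemma 2, it and its inverse are series with terms in $K(X^\alpha)$. Direct substitution gives $\Gamma^{-1}s_\xi\Gamma=\bar t_\xi$. Moreover, $\Gamma\delta^\alpha/\delta_C$ is $1$ plus terms of positive degree.

Define $J$ by
$$\Phi_\alpha=\Gamma\,\Phi^0\,\mathrm{Stab}^\alpha\,J\,\mathrm{Stab}_C^{-1}.\tag{11}$$
By (10), $J$ is $1$ plus terms $J_j$ of degree $j>0$. It satisfies
$$J\,R(\mathfrak a_C,\mathfrak a_C+\xi)\,t_\xi=\bar t_\xi\,J .$$
No wall parallel to $\alpha$ separates these two alcoves. So the terms of $R(\mathfrak a_C,\mathfrak a_C+\xi)$ are Laurent polynomials in $a$ and $z$.

Write $\bar t_\xi=\mathrm{diag}(c_p)\tau_\xi$. The equation expresses $(c_p-q^kc_{p'})(J_j)_{p'p}$ through terms of $J$ of lower degree, where $k=j-\varepsilon\langle\theta_p-\theta_{p'},\xi\rangle$. The factor $c_p-q^kc_{p'}$ does not depend on $a$. It is nonzero, because $d_\xi(p)=d_\xi(p')$ forces $k=j>0$. By induction on $j$, the terms of $J$ have no poles.

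Now (11) and Proposition 4 show that $\Phi_\alpha$ preserves the lattice belonging to $C$. Since $\Delta_\alpha$ is the same for $C_+$ and $C_-$, both lattices are preserved. ∎

The conclusion remains true if $\Delta_\alpha$ is multiplied by a series $1+O(z)$ whose coefficients are constant vectors, scalar on each component of $X^\alpha$.

**Corollary.** *$\Psi_b^{-1}\Phi_\alpha$ preserves $\widehat K_{\pm,D}[[z]]$ for every special divisor $D$ parallel to $\alpha$.*

*Proof.* For $D(u,0)$ both factors do. For $D'=D(u,m)$ with $m\ne0$, condition (i) provides $\sigma$ in some chamber $C$ with $\langle u,\sigma\rangle=-m$. By Proposition 1 and (9), both $s_\sigma\Psi_b=\Psi_bS^b_\sigma$ and $s_\sigma\Phi_\alpha=\Phi_\alpha\mathcal K_\sigma$ map the completion of $V_{D'}((z))$ onto that of $K_{C,D(u,0)}((z))$. ∎

### 4.3. Gluing

*Proof of Theorem 2.* We adjust the $\Delta_\alpha$ so that all of them are expansions of one series $\Delta$ over $\mathcal O^\circ$. Suppose this holds in orders less than $k$, and let $\theta\cdot d=k$. Apply the coefficient of $z^d$ in $\Psi_0^{-1}\Phi_\alpha$ to the class $1$. The result is
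$$f_\alpha=\Delta_{\alpha,d}(1)+g,$$
where $g$ is a vector over $\mathcal O^\circ$ that does not depend on $\alpha$. By the Corollary, the terms of $f_\alpha$ lie in $K(X^\alpha)$. In particular they are Laurent polynomials.

The equation $\tau_\sigma\Delta_\alpha=\lambda_\sigma\Delta_\alpha$ shows that $(\tau_\sigma-1)f_\alpha$ is a vector over $\mathcal O^\circ$ independent of $\alpha$. For every $\alpha$ it has no poles parallel to $\alpha$. So it is a Laurent polynomial.

The operator $\tau_\sigma-1$ multiplies $a^\nu$ by $q^{\langle\nu,\sigma\rangle}-1$. Letting $\sigma$ run over a basis, we get $f_\alpha=f+c_\alpha$, with $f\in\mathcal O^{X^A}$ independent of $\alpha$ and $c_\alpha$ constant.

By Lemma 1(b), $f+c\in K$ for a constant vector $c$. By Lemma 1(a), $c-c_\alpha$ is a scalar on each component of $X^\alpha$. Multiply $\Delta_\alpha$ by $1+z^d(c-c_\alpha)$. Its coefficient of $z^d$ becomes $f+c-g$, which completes the induction.

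Put $\Phi=\Delta W$, so that $\Phi\mathcal K_\sigma=s_\sigma\Phi$. By the Corollary, $\Psi_b^{-1}\Phi$ preserves all lattices at all special divisors, and it has no other poles. So $P_b=\Phi^{-1}\Psi_b$ is integral, and it conjugates $S_\sigma^b$ to $\mathcal K_\sigma$. ∎

## 5. Quantum difference equation and quantum K-theory ring

### 5.1. Rationality

*Proof of Theorem 3.* The series $\Delta$ is bounded. Indeed, $(\tau_\xi-1)\log\Delta=\log\lambda_\xi$ is bounded, and $\tau_\xi-1$ cannot kill a leading term of negative $\xi$-degree. So $\delta_C^{-1}\Phi\delta_C$ and its inverse are bounded.

Take a generic $\xi\in\Xi$, and let $p_0$ minimize $\langle\theta_p,\xi\rangle$. By (7), the degree zero part of $\delta_C^{-1}\Phi\delta_C$ is diagonal. Multiply $\Phi$ by a scalar series so that the entry of this part at $p_0$ is $1$.

We have $M_L=\Phi(z)^{-1}L\,\Phi(zq^L)$, which lies in $\mathcal H[[z]]$ by Proposition 1(b). In the basis $\mathrm{Stab}_C$ its coefficients are Laurent polynomials in $a$. By boundedness, their exponents lie in a fixed polytope. So all coefficients of $M_L$ lie in one finite-dimensional $\Bbbk$-subspace $\mathcal U\subset\mathcal H$.

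Suppose $M\in\mathcal H((z))$ and $Mq^L$ commutes with $\mathcal K_\sigma$ for all $\sigma$ in a sublattice of finite index. Then $\Phi Mq^L\Phi^{-1}$ commutes with the corresponding $s_\sigma$. So it equals $cLq^L$, with $c$ diagonal and independent of $a$.

Subtract $c_{p_0}M_L$ from $M$. If the result is nonzero, a coefficient of lowest order in $c-c_{p_0}$ is a nonzero constant vector in $K$ that vanishes at $p_0$. This contradicts Lemma 1(a). So $M$ is a scalar multiple of $M_L$.

Commutation with the $\mathcal K_\sigma$ is a finite linear system on $\mathcal U$ with coefficients in $\Bbbk(z)$. We have shown that its solution space has dimension one. Thus $M_L$ is a scalar series times a rational matrix.

Let $L$ be close to the ray of $\theta$, so that $p_0$ is the only minimum of $\langle L_p,\xi\rangle$. By our normalization, the degree zero part of $(M_L)_{p_0p_0}/L_{p_0}$ is $1$. So the scalar series is rational too. Such $L$ generate $\mathrm{Pic}\,X$, and $M_{L\otimes L'}(z)=M_L(z)M_{L'}(zq^L)$. ∎

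### 5.2. The limit $q\to1$

*Proof of Theorem 4.* Write $\Psi_b=\Delta_bW_b$, where $\Delta_b$ is diagonal and $W_b$ has diagonal entries $1$. Consider the equation $\theta\,\Psi_b(zq^\theta)=\Psi_bM^b_\theta$. It determines $\Delta_b(zq^\theta)/\Delta_b$ and $W_b$ recursively, with division only by $q^{\theta\cdot d}\theta_p-\theta_{p'}$ for $p\ne p'$.

By (ii) and Proposition 1(b), $W_b$ is regular at $q=1$. Since $S^b_\sigma$ is regular there, so is $\tau_\sigma(\Delta_b)/\Delta_b$. Thus
$$Q=WP_bW_b^{-1}=\Delta^{-1}\Delta_b$$
is diagonal, and $\tau_\sigma(Q)/Q$ is regular at $q=1$.

Suppose $b$ and a scalar series $g=1+O(z)$ make $gP_b$ regular in orders less than $k$. Let $\theta\cdot d=k$. The coefficients of $z^d$ in $gP_b$ and $gQ$ have the same principal part $h$ at $q=1$. It is integral and diagonal, so it has coefficients in $K_0$.

Moreover $(\tau_\sigma-1)h$ is regular. So the coefficients of $(q-1)^{-j}$ in $h$, for $j\ge2$, do not depend on $a$. They are scalars by Lemma 1(a), and we remove them by changing $g$.

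Replacing $b$ by $b+z^d\gamma$ changes $\Psi_b$, up to order $k$, only by $z^d\gamma/(1-q^{-1})$. This removes the simple pole. By induction we obtain $b$ and $g$ with $gP_b$ regular. Let $P\in\mathcal H_0[[z]]$ be its value at $q=1$.

By (5), the operator $\gamma\star_b$ equals $(1-q^{-1})P_b^{-1}\partial_\gamma P_b$, so it is integral. Also
$$(1-q^{-1})\,\partial_\gamma S^b_\sigma=[S^b_\sigma,\gamma\star_b].$$
The left side vanishes at $q=1$. So $P(\gamma\star_b)P^{-1}$ lies in the Bethe algebra.

Conversely, any element of the Bethe algebra becomes diagonal after conjugation by $W|_{q=1}$. Its coefficients of lowest order are therefore diagonal and integral, hence classes in $K_0$. Subtract the corresponding quantum multiplications and iterate. This proves the isomorphism.

Finally, $M_L$ is $g(zq^L)/g(z)$ times a series $L+O(z)$ that is regular at $q=1$. The normalization in Section 5.1 forces the scalar factor to be regular too. So $M_L|_{q=1}$ exists, is rational, and lies in the Bethe algebra. By (ii), $M_\theta|_{q=1}$ has simple spectrum, so it generates the localized ring. ∎

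## 6. Flag varieties, slices and spin chains

### 6.1. The examples

*Proof of Theorem 5.* (1) The roots of $T^*(G/P)$ are roots of the adjoint group $G$, so they are primitive. An ample weight separates the fixed points. The components of $X^\alpha$ are points and copies of $T^*\mathbb P^1$. The tangent bundle of $G/P$ is a level. For $P=B$, each root of $G$ occurs once in every $T_pX$, so $E=0$ is a level.

On $T^*\mathbb P^1$, with tangent weights $(u,\hbar/u)$ and $(u^{-1},\hbar u)$, Proposition 2 gives
$$\mathrm{Stab}_+=\begin{pmatrix}[\hbar/u]&0\\ [\hbar]u^{-1/2}&[u^{-1}]\end{pmatrix},\qquad\mathrm{Stab}_-=\begin{pmatrix}[u]&[\hbar]u^{1/2}\\0&[\hbar u]\end{pmatrix}.\tag{12}$$
This yields (2).

(3) Take the framing torus, a generic stability parameter and a polarization. The roots are the $a_i/a_j$. The remaining conditions follow from the tensor product structure [MO, §2.4], because minuscule representations have one-dimensional weight spaces.

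(2) We use the description of slices in [KWWY, D1]. A point of $X$ is a chain $(x_0=1,x_1,\dots,x_n)$ in the affine Grassmannian, with steps of types $\lambda_i$ and with $x_n$ in the transversal slice at $\mu$. Identify weights and coweights by the basic form.

The fixed points are the sequences $(\mu_i)$ with $\mu_i$ in the Weyl orbit of $\lambda_i$ and $\sum\mu_i=\mu$. Up to a term independent of $p$, the $A$-weights of $T_pX$ are the roots $\beta$ with $(\beta,\mu_i)=1$, taken for each $i$. There are line bundles $L_i$ with $A$-weights $\mu_i-\lambda_i$, and they span $\mathrm{Pic}(X)\otimes\mathbb Q$. This gives (i) and (ii).

A component of $X^\alpha$ is a resolved slice $Y(\ell,m)$ for $PGL_2$. Here $m=(\alpha,\mu)$, and $\ell$ is the number of $i$ with $(\alpha,\mu_i)\ne0$. By [MV] and the explicit formula in its appendix, $Y(\ell,m)$ is a point or, equivariantly, a Nakajima variety of type $A_{\ell-1}$ with two framing lines. One of these lines is scaled by $a^\alpha$. The stability chamber consists of the classes that are positive on the lines along which a single $x_j$ moves, so it contains every ample class. This gives (iii).

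In type A, [MV] also provides a polarization. In types D and E, the stabilizer of a minuscule weight $\nu$ in the Weyl group acts irreducibly on $\nu^\perp$. Hence
$$\tfrac12\sum_{(\beta,\nu)=1}\beta^2=k\,\nu^2+\text{a multiple of the basic form}.$$
Taking the trace and evaluating at $\nu$ determines $k$:

| $\nu$ | $D_r$, vector | $D_r$, spinor | $E_6$ | $E_7$ |
|---|---|---|---|---|
| $k$ | $r-2$ | $2$ | $3$ | $4$ |

Let $k_i$ correspond to $\lambda_i$. The class of $k_i\lambda_i$ modulo the root lattice does not depend on $i$. It is the vector class in $D_r$ for odd $r$, and it is zero otherwise. So $\chi_i=k_i\lambda_i-k_1\lambda_1$ is a character of $A$. Since $\sum\mu_i$ is constant, expanding the squares shows that
$$E=\sum_i(k_i-1+a^{\chi_i})\,L_i$$
satisfies (1). ∎

### 6.2. Slices for $PGL_2$

Put $u=a^\alpha$. The fixed points of $Y(\ell,m)$ are the sign sequences $(e_1,\dots,e_\ell)$ with sum $m$. They label a basis of a weight space of $(\mathbb C^2)^{\otimes\ell}$. Let $h_j=e_1+\dots+e_j$. The tangent line along the $j$-th step has weight $X_j^2$, where
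$$X_j=(u\hbar^{-h_{j-1}})^{e_j/2}.$$

We use the coproduct $\mathsf E\mapsto\mathsf E\otimes1+\mathsf K\otimes\mathsf E$, $\mathsf F\mapsto\mathsf F\otimes\mathsf K^{-1}+1\otimes\mathsf F$. Let $\iota$ reverse all signs.

**Lemma 3.** *(a) Every $U_v(\mathfrak{sl}_2)$-intertwiner $B$ between tensor powers of $\mathbb C^2$ satisfies $R_\alpha B=(\iota B\iota)R_\alpha$.*

*(b) $R_\alpha$ commutes with*
$$\rho:(e_1,\dots,e_\ell)\mapsto(uv^{-m})^{e_\ell/2}(e_\ell,e_1,\dots,e_{\ell-1}).$$

*Proof.* (a) The divisor $\{x_{j-1}=x_{j+1}\}$ is a $\mathbb P^1$-bundle over $Y(\ell-2,m)$. As in [CK], it defines cup and cap correspondences. With $u'=u\hbar^{-h_{j-1}}$, they are given at fixed points by
$$(\mathrm{cup}\,\gamma)_{+-}=[\hbar/u']\gamma,\qquad(\mathrm{cup}\,\gamma)_{-+}=[\hbar u']\gamma,\qquad\mathrm{cap}\,\gamma=\frac{\gamma_{+-}-\gamma_{-+}}{[u']}.$$

They respect attracting sets, so their matrices in stable bases are Laurent polynomials in $u^{1/2}$. These matrices have finite limits at $u=0$ and $u=\infty$, so they are constant. As $u\to\infty$ we have $U_+\to1$. In the basis $\mathrm{Stab}_+$ this gives
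$$\mathrm{cup}=(+-)-v(-+),\qquad\mathrm{cap}(+-)=-v^{-1},\qquad\mathrm{cap}(-+)=1.$$
As $u\to0$ we have $U_-\to1$. In the basis $\mathrm{Stab}_-$ this gives the same formulas with the labels $+$ and $-$ exchanged. These are the standard cups and caps, and they generate all intertwiners.

(b) Put $T_j=v+\mathrm{cup}_j\mathrm{cap}_j$. In the basis $\mathrm{Stab}_+$ it acts by $v$ on equal signs, and
$$T(-+)=(+-),\qquad T(+-)=(-+)+(v-v^{-1})(+-).$$
The fixed point formulas show that $T_i$ commutes with $X_j$ for $j\ne i,i+1$. A computation with (12) gives $T_jX_{j+1}T_j=vX_j$.

By the braid relations and $\rho T_i=T_{i+1}\rho$, the operators
$$X_j'=v^{\,j-\ell/2}\,T_{j-1}^{-1}\cdots T_1^{-1}\,\rho\,T_{\ell-1}\cdots T_j$$
satisfy the same relations with the $T_i$.

The minimal fixed point is $(-^k,+^{\ell-k})$, where $k=(\ell-m)/2$. Its stable class is an eigenvector of both $X_j$ and $X_j'$. In both cases the eigenvalue is $u^{-1/2}v^{1-j}$ for $j\le k$, and $u^{1/2}v^{2k+1-j}$ for $j>k$. This vector is cyclic for the $T_i$, and the relations move any $X_j$ past any $T_i$. So $X_j=X_j'$.

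Thus $\rho$ is the matrix of the geometric operator $v^{\ell/2-1}X_1T_1^{-1}\cdots T_{\ell-1}^{-1}$ in the basis $\mathrm{Stab}_+$. The substitution $(u,e,m)\mapsto(u^{-1},-e,-m)$ fixes $X_j$ and $\rho$. So the same argument shows that this operator also has matrix $\rho$ in the basis $\mathrm{Stab}_-$. ∎

### 6.3. Geometric realization of the qKZ equation

The argument is modelled on the compatibility of the qKZ equation with the dynamical Weyl group [EV].

*Proof of Theorem 6.* Put $z^d=\prod z_i^{L_i\cdot d}$. The affine Weyl group acts on the weight basis of $V_\lambda(z)$. Its finite part permutes the basis, and a translation $\sigma$ multiplies the vector of weight $\nu$ by $z^{(\nu,\sigma)}$.

We fix the evaluation parameter as follows. Each Chevalley generator $\mathsf E_j$ acts as the simple reflection $r_j$ on vectors of $j$-th weight $-1$, and by zero on the others. The generator $\mathsf F_j$ does the same for weight $+1$. On the tensor product, the translation $\sigma$ then acts as $z^{d_\sigma}$, up to a scalar.

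Consider the slices for all orderings of the $\lambda_i$ together. Let $\mathfrak a_0$ be the fundamental alcove, and let $\check R$ be one of the intertwiners. For $\mathfrak a=w\mathfrak a_0$ put $\check R^{\mathfrak a}=w\check Rw^{-1}$.

Let $\mathfrak a'=wr_j\mathfrak a_0$, and let $y$ lie on the common wall. Let $\beta$ be the root of that wall which increases towards $\mathfrak a$. The operator $B=z^{-d_y}\check R^{\mathfrak a}z^{d_y}$ intertwines the copy of $U_v(\mathfrak{sl}_2)$ for $\beta$. Under this copy, the tensor product splits into the blocks $(\mathbb C^2)^{\otimes\ell}$ of Section 6.2. Also $z^{-d_y}\check R^{\mathfrak a'}z^{d_y}=\iota B\iota$. By Lemma 3(a),
$$R(\mathfrak a',\mathfrak a)\,\check R^{\mathfrak a}=\check R^{\mathfrak a'}R(\mathfrak a',\mathfrak a).$$
For $\sigma$ in the coroot lattice, $\check R^{\mathfrak a_0+\sigma}=z^{d_\sigma}\check Rz^{-d_\sigma}$. So $\check R$ intertwines the operators $R(\mathfrak a_0,\mathfrak a_0+\sigma)t_\sigma$.

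Next, $\rho$ intertwines every $R_\alpha$. On a block to which the last factor contributes, this is Lemma 3(b). On the other blocks $\rho$ is a scalar. When $V_i$ is the last factor, $\rho\,q^{z_i\partial/\partial z_i}$ also intertwines the $t_\sigma$, once $\rho$ is divided by the scalar $a^{\lambda_i}$.

Hence (3), normalized in this way, commutes with $\mathcal K_\sigma$ on the coroot lattice. In the stable basis of every chamber its matrix is a Laurent polynomial in $a$, so it is integral. By the uniqueness in Section 5.1, it is a scalar multiple of $M_{L_i}q^{L_i}$.

At $q=1$, the operator (3) is proportional to the transfer matrix with auxiliary space $V_i$. By Theorem 4, these operators generate the localized ring and have simple joint spectrum. Every other transfer matrix commutes with them, so it lies in this ring. ∎

## Appendix. Stable envelopes without a polarization

We prove Proposition 2 by a variant of the interpolation argument of [O3].

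*Existence.* Fix $p$, and start with the class $\gamma$ of the closure of its attracting cell. Go down through the points $p'<p$, along a linear extension of the order. Assume the bound holds above $p'$.

Let $\varphi$ be the current entry $U_{p'p}$, multiplied by $a^{\varepsilon(\theta_p-\theta_{p'})}$. Then $\varphi\in a^\lambda\mathcal O^\circ$, where $\lambda$ is not an integral weight, by the choice of $\varepsilon$. Adding multiples of the class of the cell of $p'$ changes $\varphi$ by an arbitrary element of $a^\lambda\mathcal O$.

Let $\xi$ lie in a facet contained in $\alpha^\perp$. We claim that the terms of $\varphi$ of negative $\xi$-degree have no poles. Let $Y\ni p'$ be the component of $Z^\alpha$. Divide $\gamma|_Y$ by the Euler class of the $C$-repelling normal bundle of $Y$, and expand by $\xi$-degree. Each term lies in $K_C(Y)$.

The remaining normalizing factor has the same $\xi$-degree at all fixed points of $Y$. So a term that contributes in negative degree vanishes at the points of $Y$ above $p'$. Its value at $p'$ is then divisible by the repelling Euler class in $Y$. This proves the claim.

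Let $\varphi_{C'}$ be the Laurent expansion of $\varphi$ in the direction of a chamber $C'$. Let $\nu$ be an exponent congruent to $\lambda$, so that $\nu\neq0$. By the claim, the coefficient of $a^\nu$ in $\varphi_{C'}$ does not change across a facet that meets the half-space $\{\nu<0\}$. This half-space is convex. So the coefficient has one value $g_\nu$ for all chambers that meet it.

For large $\nu$ we have $g_\nu=0$, since each $\varphi_{C'}$ is supported within bounded distance of the cone dual to $C'$. Thus $\sum g_\nu a^\nu\in a^\lambda\mathcal O$, and $\varphi-\sum g_\nu a^\nu$ is bounded.

*Uniqueness.* The highest nonzero entry of the difference of two solutions would be a bounded element of $a^\lambda\mathcal O$. There is no such element, because $\lambda$ is not integral.

*Adjacent chambers.* By (4) and (7), $\overline U_{C_\pm}$ is block diagonal over the components of $Z^\alpha$. It is bounded. By the expansion used above, its columns satisfy the lattice condition on $Z^\alpha$ for $\zeta\otimes(\det N_-)^{1/2}$. Uniqueness identifies it with the corresponding matrix of $Z^\alpha$.

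The matrix
$$\mathrm{Stab}_{C_-}^{-1}\mathrm{Stab}_{C_+}=U_{C_-}^{-1}\,\delta_{C_-}^{-1}\delta_{C_+}\,U_{C_+}$$
is bounded. Its poles are parallel to $\alpha$, because $K_{C_+}$ and $K_{C_-}$ agree at all other divisors. Boundedness for $\xi$ and $-\xi$ makes it homogeneous of degree zero. So it equals its degree zero part, which is the $R$-matrix of $Z^\alpha$. ∎
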